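\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem*{thmvol}{Theorem \ref{volume}}
\newtheorem*{thmhom}{Theorem \ref{homology}}
\numberwithin{equation}{section}

\begin{document}

\title{The volume and homology of a random 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the hyperbolic volume of a random 3-manifold to first order. If a Heegaard diagram of genus $g$ is chosen uniformly among those with at most $L$ crossings, then with probability tending to $1$ the manifold is hyperbolic, of volume asymptotic to $\frac{5\pi}{3}(g-1)\log L$. The ratio $\log|H_1|/\vol$ also converges to an explicit constant. As $g\to\infty$ this constant tends to $1/6\pi$, the value predicted by $L^2$-torsion. Similarly, when pseudo-Anosov maps are counted by dilatation $\lambda$, almost all have mapping tori of volume asymptotic to $\frac{5\pi}{3}(g-1)\log\lambda$.

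These results come from an exact formula for the mean renormalized volume along the Teichm\"uller flow. It holds for every ergodic $\SL\R$-invariant probability measure on quadratic differentials, and depends only on the orders of the zeros.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How big is a typical 3-manifold? Two basic measures of size are the hyperbolic volume and the order of the first homology. In this paper we determine the growth rates of both for a random manifold of fixed Heegaard genus, and compare them.

Dunfield and Thurston \cite{DT} studied the manifolds obtained by gluing two handlebodies along a random walk in the mapping class group. They showed that the homology is usually finite and large, and conjectured that these manifolds are hyperbolic, with volume linear in the length of the walk. Maher proved the conjecture \cite{Ma1}. Viaggi then showed that the volume per step converges \cite{Vi}, and the homology is known to grow exponentially \cite{B+}. Viaggi's limit is supplied by an ergodic theorem. To our knowledge, the growth rate of the volume has not been evaluated in any model of random 3-manifold, so that there has been no way to compare it with that of the homology. We will see that it has a simple closed form in a second model, which was proposed in \cite[\S2.10]{DT} but not studied there.

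\subsection{Random Heegaard diagrams}
Fix a closed oriented surface $\Sigma$ of genus $g\ge2$, with mapping class group $\M_g$. A \emph{cut system} is an isotopy class of $g$ disjoint curves with connected complement. A \emph{Heegaard diagram} is an ordered pair of cut systems, up to the action of $\M_g$, and its \emph{complexity} is their geometric intersection number. There are finitely many diagrams of complexity at most $L$. Choose one uniformly, and let $N$ be the closed 3-manifold it describes.

\begin{thmvol}
As $L\to\infty$, the probability that $N$ is hyperbolic tends to $1$, and
\[
\frac{\vol(N)}{\log L}\longrightarrow\frac{5\pi}{3}(g-1)\quad\text{in probability.}
\]
\end{thmvol}

The same holds, with $T$ in place of $\log L$, if the gluing map is chosen uniformly among those that move a point of Teichm\"uller space by at most $T$.

\subsection{Homology}
The $L^2$-torsion of a closed hyperbolic 3-manifold is $-\vol/6\pi$. This leads one to expect that for suitable large manifolds the logarithm of the order of the torsion in $H_1$ is close to $\vol/6\pi$. Bergeron and Venkatesh conjectured this for congruence towers \cite{BV}, and L\^e proved the upper bound for all exhausting regular towers \cite{Le}. It is not a universal law: Brock and Dunfield built homology spheres that converge to $\mathbb H^3$ in the Benjamini--Schramm sense \cite{BD}. We show that it is the typical behavior in large genus. Let $c_g>0$ be the area Siegel--Veech constant of the principal stratum of quadratic differentials in genus $g$.

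\begin{thmhom}
As $L\to\infty$, the probability that $H_1(N;\Z)$ is finite tends to $1$, and
\[
\frac{\log|H_1(N;\Z)|}{\vol(N)}\longrightarrow\frac1{6\pi}+\frac{\pi c_g}{5(g-1)}\quad\text{in probability.}
\]
As $g\to\infty$ the right-hand side is $\frac1{6\pi}+\frac{\pi}{20g}+o(1/g)$.
\end{thmhom}

For example, $\pi^2c_2/3=19/18$ \cite{DGZZ}. So a random diagram of genus 2 gives a manifold with volume about $\frac{5\pi}3\log L$ and homology of order $L^{4/3+o(1)}$.

\subsection{Mapping tori}
Let $\phi\in\M_g$ be pseudo-Anosov, with dilatation $\lambda(\phi)$ and mapping torus $M_\phi$. The ratio $\vol(M_\phi)/\log\lambda(\phi)$ was investigated in \cite{KKT}. It can be arbitrarily small, and Kojima and McShane proved that it is at most $6\pi(g-1)$ \cite{KM}; see also \cite{BB}. The following special case of Theorem~\ref{tori} says that it is nearly always close to $5/18$ of their bound.

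\begin{theorem}\label{introtori}
Choose $\phi$ uniformly among the pseudo-Anosov conjugacy classes in $\M_g$ with $\lambda(\phi)\le L$. As $L\to\infty$,
\[
\frac{\vol(M_\phi)}{\log\lambda(\phi)}\longrightarrow\frac{5\pi}3(g-1)\quad\text{in probability.}
\]
\end{theorem}

For once-punctured torus bundles the corresponding constant is $\pi/2$ (Section~\ref{ptorus}).

\subsection{Teichm\"uller discs}
All of these results rest on one identity. Consider quadratic differentials with zeros of orders $d_1,\dots,d_m$, and set
\begin{equation}\label{v}
v=\frac\pi4\sum_{j=1}^m\frac{d_j(d_j+4)}{d_j+2}.
\end{equation}
For $4g-4$ simple zeros this is $v_g=\frac{5\pi}3(g-1)$. The two ends of a Teichm\"uller segment of length $t$ determine a quasi-Fuchsian manifold. We show in Theorem~\ref{mean} that the mean of its renormalized volume, for any ergodic $\SL\R$-invariant probability measure on the stratum, is exactly
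\[
v\log\cosh t .
\]
The reason is that the derivative of the volume can be written in terms of singular integrals over a flat surface. Such an integral would vary holomorphically over a Teichm\"uller disc, except that the small circles removed around the cone points turn into ellipses. The resulting error is explicit, and invariance of the measure determines the rest.

The idea of integrating the derivative of renormalized volume along a path in Teichm\"uller space is due to Schlenker \cite{Sc}, and renormalized volume is used for related purposes in \cite{KM,BB,Vi}. The sum in (\ref{v}) is familiar from the formula of Eskin, Kontsevich and Zorich for the sum of Lyapunov exponents \cite{EKZ}, and Schwarzian derivatives taken in flat coordinates occur in the related work \cite{KZ}. To second order in $t$, our identity computes the mean square Weil--Petersson speed of a Teichm\"uller geodesic, a quantity implicit in \cite{EKZ}. For large $t$ it identifies the first term of their formula as hyperbolic volume per unit time, divided by $6\pi$. This is what gives Theorem~\ref{homology}.

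\subsection{Outline of contents}
Section~\ref{models} compares the models, and reduces questions about them to questions about typical Teichm\"uller rays. Section~\ref{renorm} proves the mean value formula. We apply it to mapping tori in Section~\ref{sectori} and to Heegaard splittings in Section~\ref{secvol}. Section~\ref{sechom} treats homology.

\section{Models of random 3-manifolds}\label{models}

Fix a handlebody $H$ with boundary $\Sigma$. Let $\D$ be the set of its \emph{meridians}, the essential curves that bound discs in $H$, and fix a cut system $\alpha\subset\D$. For $\phi\in\M_g$, let $N_\phi$ be the manifold with diagram $(\alpha,\phi\alpha)$. Note that $N_{\phi^{-1}}\cong N_\phi$.

\subsection{The Teichm\"uller flow}\label{flow}
Let $\T$ be the Teichm\"uller space of $\Sigma$, with the metric $d=\frac12\log K$. Let $\Q$ be the bundle of holomorphic quadratic differentials of area $1$ over $\T$, and write $X_q$ for the surface underlying $q$. Away from its zeros, $q=d\zeta^2$ for a flat coordinate $\zeta=x+iy$. A zero of order $d_j$ has cone angle $2\pi k_j$, where $k_j=(d_j+2)/2$, and in these terms
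\[
v=\frac\pi2\sum_j\bigl(k_j-k_j^{-1}\bigr).
\]
The group $\SL\R$ acts on flat coordinates. With $g_t=\mathrm{diag}(e^t,e^{-t})$, the path $X_{g_tq}$ is a geodesic of unit speed, with initial tangent vector $\mu_q=d\bar\zeta/d\zeta$.

Let $\xi^+(q)$ and $\xi^-(q)$ be the measured foliations $|dx|$ and $|dy|$, so that $\xi^\pm(g_tq)=e^{\pm t}\xi^\pm(q)$. We identify foliations with laminations, and call $\xi$ \emph{uniquely ergodic} if it has zero intersection number only with its own multiples. We will often use the following observation, and its analog for negative times.

\begin{lemma}\label{short}
Suppose $q_n\to q$ and $t_n\to\infty$, and that $\xi^+(q)$ is uniquely ergodic. If the curves $\gamma_n$ have bounded extremal length on $X_{g_{t_n}q_n}$, then $\gamma_n\to\xi^+(q)$ in $\PML$.
\end{lemma}

\begin{proof}
The flat length of $\gamma_n$ in $g_{t_n}q_n$ is bounded, so $i(\gamma_n,\xi^+(q_n))=O(e^{-t_n})$. Hence any projective limit of the $\gamma_n$ has zero intersection with $\xi^+(q)$.
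\end{proof}

By an \emph{invariant measure} we mean an ergodic $\SL\R$-invariant probability measure $\nu$ on a stratum of $\Q/\M_g$. For such a measure, $g_t$ is ergodic by Mautner's lemma, and $\xi^\pm(q)$ are almost surely uniquely ergodic \cite{KMS}. If $\ell(q)$ is the length of the shortest saddle connection, then $1/\ell$ is $\nu$-integrable \cite{EMa}. The main example is the Masur--Veech measure, which is carried by the principal stratum and has full support. When no measure is named, ``almost every $q$'' refers to its lift to $\Q$.

\subsection{Balls in the mapping class group}
Fix $X\in\T$ and set
\[
B_T=\{\phi\in\M_g : d(X,\phi X)\le T\},\qquad h=6g-6 .
\]
Generic elements of $B_T$ were studied by Maher \cite{Ma2}. Let $\mathbf m$ be the projection to $\T$ of the Masur--Veech measure, and $s_X$ the conditional measure on the fiber over $X$. We use two results of Athreya, Bufetov, Eskin and Mirzakhani \cite[Thm.~1.2, Prop.~2.5]{ABEM}. First, $|B_T|$ is asymptotic to a positive multiple of $e^{hT}$. Second, in polar coordinates about $X$ one has $d\mathbf m\le Ce^{ht}\,ds_X\,dt$ over any fixed compact part of moduli space.

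The \emph{upper density} of $\E\subset\M_g$ is $\limsup|\E\cap B_T|/|B_T|$. It is unchanged by $\phi\mapsto\phi^{-1}$. By the first result, having density zero does not depend on $X$, and $d(X,\phi X)/T\to1$ in probability on $B_T$. In particular we are free to move $X$. So by Fubini's theorem we may assume that any given property of almost every $q$ holds $s_X$-almost everywhere.

\begin{lemma}\label{rays}
Let $\E\subset\M_g$. Let $\Omega$ be the set of $q$ over $X$ such that $d(X_{g_tq},\E X)\le1$ for arbitrarily large $t$. Then the upper density of $\E$ is at most $Cs_X(\Omega)$, where $C$ depends only on $X$.
\end{lemma}

\begin{proof}
Let $\Omega_t$ be the set of $q$ with $d(X_{g_tq},\E X)\le1$. The unit balls about the points $\phi X$ have equal measure and bounded overlap, so
\[
|\E\cap B_T|\le C\int_0^{T+1}e^{ht}s_X(\Omega_t)\,dt .
\]
By Fatou's lemma, $\limsup_t s_X(\Omega_t)\le s_X(\Omega)$.
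\end{proof}

\subsection{Heegaard diagrams}
The next proposition lets us pass from balls to diagrams.

\begin{proposition}\label{diagrams}
There are constants $C,c>0$ such that for large $L$:
\begin{enumerate}
\item every diagram of complexity at most $L$ is $(\alpha,\phi\alpha)$ for some $\phi\in B_{\log L+C}$;
\item there are at least $cL^h$ such diagrams.
\end{enumerate}
\end{proposition}

Thus if a property of $N_\phi$ fails for only $o(e^{hT})$ elements of $B_T$, where $T=\log L+C$, then it fails for a vanishing proportion of the diagrams of complexity at most $L$.

\begin{proof}
Let $G$ be a cut system or a one-vertex triangulation, meeting $\alpha$ in $n$ points and forming no bigons with it. We claim that some element of $\Stab(\alpha)$ carries $G$, up to isotopy, to a graph of length $O(n+1)$ on $X$. Cutting along $\alpha$ turns $G$ into a set of essential arcs, together with either at most $g$ closed curves or the star of the vertex. After parallel arcs are merged, there are only finitely many such configurations up to homeomorphisms that preserve each boundary component. So we can arrange that each piece has bounded length. The strands crossing the collar of a curve of $\alpha$ are parallel, so Dehn twists give them all bounded length too. This proves the claim.

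By the claim, a diagram of complexity at most $L$ can be written as $(\alpha,\beta)$, where $\beta$ has length $O(L)$ on $X$. Then $\beta$ meets a fixed geodesic one-vertex triangulation $\Delta$ of $X$ in $O(L)$ points. Choose $\phi$ with $\phi\alpha=\beta$. Applying the claim to $\phi^{-1}\Delta$, we can modify $\phi$ within $\phi\Stab(\alpha)$ so that $\phi^{-1}\Delta$ has length $O(L)$. Then $\phi^{-1}$ multiplies the length of every closed curve by at most $O(L)$. On the fixed surface $X$, length is comparable to the square root of extremal length. So Kerckhoff's formula for $d$ gives $d(X,\phi X)\le\log L+C$, which is (1).

For (2), choose a measured lamination that meets the complement of $\alpha$ in a maximal system of arcs, and let $U$ be a small compact neighborhood of it. All laminations in $U$ give the same arc system, and have bounded twisting per strand about $\alpha$. Hence only finitely many elements of $\Stab(\alpha)$ move some point of $U$ into $U$. Mirzakhani proved that the $\M_g$-orbit of a multicurve, scaled by $1/L$ and weighted by $L^{-h}$, converges to a positive multiple of Thurston's measure \cite{Mi}. So $LU$ contains at least $c'L^h$ cut systems $\beta$, and boundedly many of them give any one diagram $(\alpha,\beta)$.
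\end{proof}

\section{Renormalized volume along Teichm\"uller discs}\label{renorm}

\subsection{Renormalized volume}
For $X,Y\in\T$, let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$. Its domain of discontinuity gives an injective holomorphic map $f_{X,Y}$ from the universal cover of $X$ to the Riemann sphere. The Schwarzian derivative of $f_{X,Y}$ with respect to the Fuchsian coordinate $f_{X,X}$ is a holomorphic quadratic differential $S(X,Y)$ on $X$. Recall the Kraus--Nehari inequality: if $f$ is injective on a disc of radius $r$, then $|\{f;\zeta\}|\le6/r^2$ at the center. It shows that $|S(X,Y)|\le3/2$ in the hyperbolic metric.

Let $V(X,Y)$ be the renormalized volume of $Q(X,Y)$, normalized by $V(X,X)=0$. It is a smooth symmetric function, and we need just two facts about it \cite{TT,KS,Sc}; our conventions are those of \cite{BBB}.
\begin{itemize}
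\item It differs from the volume of the convex core by at most a constant depending on $g$.
\item Its derivative in $X$, in the direction of a Beltrami differential $\mu$, is
\begin{equation}\label{dV}
dV(\mu)=\re\int_XS(X,Y)\,\mu\;dx\,dy .
\end{equation}
\end{itemize}
In particular, $V$ is Lipschitz in each variable for both the Teichm\"uller and Weil--Petersson metrics. This section is devoted to the following result.

\begin{theorem}\label{mean}
Let $\nu$ be an invariant measure on a stratum, and define $v$ by \eqref{v}. Then for every $t\geq 0$,
\[
\int V(X_q,X_{g_tq})\,d\nu(q)=v\log\cosh t .
\]
Moreover, $V(X_q,X_{g_tq})/t\to v$ as $t\to\infty$, for $\nu$-almost every $q$.
\end{theorem}

\subsection{The Schwarzian in flat coordinates}
The Fuchsian coordinate in (\ref{dV}) does not vary holomorphically with $X$, so we replace it by the flat one. For $q\in\Q$ and $Y\in\T$, let $\Theta=\{f_{X_q,Y};\zeta\}$. This is a holomorphic function on the complement of the zeros of $q$. Let $r$ denote the flat distance to the set of zeros, and put
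\[
\Phi(q,Y)=\lim_{\epsilon\to0}\int_{r>\epsilon}\Theta\,dx\,dy .
\]

\begin{lemma}\label{bound}
The limit exists, and $|\Phi(q,Y)|\le C(1+|\log\ell(q)|)$, where $C$ depends only on $g$. Within distance $\ell/2$ of a zero of cone angle $2\pi k$, with $\zeta$ centered at that zero,
\begin{equation}\label{pole}
\Bigl|\zeta^2\Theta-\tfrac12(1-k^{-2})\Bigr|\le12\,(2|\zeta|/\ell)^{1/k}.
\end{equation}
\end{lemma}

\begin{proof}
The flat metric is nonpositively curved, so the Euclidean disc of radius $r$ about any point embeds in the universal cover. Hence $|\Theta|\le6/r^2$.

The open $\ell/2$-neighborhoods of the zeros are disjoint embedded cones, on which $r=|\zeta|$. On such a cone, $u=\zeta^{1/k}$ is a holomorphic coordinate, and the chain rule gives
\[
\zeta^2\Theta=\tfrac12(1-k^{-2})+k^{-2}u^2\{f_{X_q,Y};u\}.
\]
This is holomorphic in $u$ and bounded by $6$, so the Schwarz lemma gives (\ref{pole}).

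Since $\Theta$ is a Laurent series in $u$, its mean over the circle $|\zeta|=\rho$ does not depend on $\rho$, and so has modulus at most $24/\ell^2$. Therefore the limit exists, and the cones contribute $O(1)$ to it. The set $\{r\le\rho\}$ has area $O(\rho^2)$ and the total area is $1$. So the rest of the surface contributes at most $6\int_{r\ge\ell/2}r^{-2}=O(1+|\log\ell|)$.
\end{proof}

The chain rule also gives
\begin{equation}\label{diff}
\Phi(q,Y)-\Phi(q,X_q)=\int S(X_q,Y)\,\mu_q\;dx\,dy,
\qquad
\Phi(e^{2i\theta}q,Y)=e^{-2i\theta}\Phi(q,Y).
\end{equation}

Now we let both arguments of $\Phi$ move in the Teichm\"uller disc of $q$. For $|z|<1$ put $\zeta_z=\zeta+z\bar\zeta$, and let $A_z\in\SL\R$ be the map $\zeta\mapsto\zeta_z/\sqrt{1-|z|^2}$. Then $A_{\tanh t}=g_t$. Write $X_z=X_{A_zq}$, and define
\[
I_q(z,w)=\frac{\Phi(A_zq,X_w)}{1-|z|^2}.
\]
The next lemma is the key step.

\begin{lemma}\label{anomaly}
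The function $I_q(z,w)-v\,\bar z/(1-|z|^2)$ is holomorphic in $(z,\bar w)$.
\end{lemma}

\begin{proof}
Regard $f=f_{X_z,X_w}$ as a map on the universal cover of the fixed surface $X_q$. It is the restriction of the normalized solution of a Beltrami equation, whose coefficient is $z\mu_q$ on one half-plane and the reflection of $w\mu_q$ on the other. By the Ahlfors--Bers theorem, its value at each point is holomorphic in $(z,\bar w)$. Away from the zeros, $f$ is a holomorphic function of $\zeta_z$. Since $\partial\zeta_z/\partial\zeta=1$, its complex derivatives with respect to $\zeta_z$ are the partial derivatives $\partial^nf/\partial\zeta^n$. Therefore $\Theta_{z,w}=\{f;\zeta_z\}$ is holomorphic in $(z,\bar w)$ at each fixed point of the surface.

The map $A_z$ preserves the area form $dx\,dy$ of $q$. Rescaling the coordinate accounts for the factor $1-|z|^2$, and we get
\[
I_q(z,w)=\lim_{\epsilon\to0}\int_{|\zeta_z|>\epsilon}\Theta_{z,w}\,dx\,dy,
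\]
where the inequality is imposed near each zero. Let $I^0_q(z,w)$ be the corresponding limit over the regions $|\zeta|>\epsilon$, which do not depend on $z$.

By (\ref{pole}), near a zero $\Theta_{z,w}$ is the sum of $\frac12(1-k^{-2})\zeta_z^{-2}$ and a term which is $O(|\zeta|^{1/k-2})$, locally uniformly in $(z,w)$. The latter term is integrable. Write $\zeta=\rho e^{i\theta}$ and $\omega=e^{-2i\theta}$, and note that $\omega$ goes around the unit circle $2k\in\Z$ times as we go around the zero. Then
\[
\zeta_z^{-2}=\frac{\omega}{\rho^2(1+z\omega)^2}=\rho^{-2}\sum_{n\ge1}n(-z)^{n-1}\omega^n ,
\]
which has mean zero on each circle $|\zeta|=\rho$. So the limit defining $I_q^0$ converges locally uniformly, and $I_q^0$ is holomorphic in $(z,\bar w)$.

Only the leading terms contribute to $I_q-I_q^0$. The condition $|\zeta_z|>\epsilon$ reads $\rho>\epsilon/|1+z\omega|$. Integrating first in $\rho$, we see that each zero contributes
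\[
\tfrac12(1-k^{-2})\int_0^{2\pi k}\frac{\omega}{(1+z\omega)^2}\,\log|1+z\omega|\,d\theta .
\]
For $n\ge1$, the coefficient of $\bar\omega^n$ in $\log|1+z\omega|$ is $(-1)^{n-1}\bar z^n/2n$. Hence the integrand has mean $\frac12\bar z\sum_{n\ge1}|z|^{2n-2}$, and the contribution is
\[
\frac\pi2\bigl(k-k^{-1}\bigr)\frac{\bar z}{1-|z|^2}.
\]
Summing over the zeros proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mean}]
The function $q\mapsto I_q(z,w)$ is $\M_g$-invariant. By Lemma~\ref{bound} it is bounded by a multiple of $1+|\log\ell(q)|$, locally uniformly in $(z,w)$. So $I(z,w)=\int I_q(z,w)\,d\nu$ is defined, and
\[
G(z,\bar w)=I(z,w)-\frac{v\bar z}{1-|z|^2}
\]
is holomorphic. Since $\nu$ is invariant under $A_z$,
\[
(1-|z|^2)\,I(z,z)=\int\Phi(q,X_q)\,d\nu .
\]
This vanishes, by rotation invariance and (\ref{diff}). A holomorphic function of $(z,\bar w)$ is determined by its values on $w=z$. Hence $G(z,\bar w)=-v\bar w/(1-z\bar w)$, and in particular $I(0,-\tanh s)=v\tanh s$.

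Now set
\[
F_s(q)=\re\int S(X_q,X_{g_{-s}q})\,\mu_q\;dx\,dy .
\]
These functions are uniformly bounded. By (\ref{diff}) and what we just proved, $\int F_s\,d\nu=v\tanh s$. By (\ref{dV}),
\begin{equation}\label{integral}
V(X_q,X_{g_tq})=\int_0^tF_s(g_sq)\,ds .
\end{equation}
Integrating against $\nu$ gives the first assertion.

For each $q$, the map $w\mapsto S(X_q,X_w)$ is bounded and antiholomorphic, so it has radial limits in almost every direction. By rotation invariance, $F_s$ converges $\nu$-almost everywhere to a function $F$, and $\int F\,d\nu=v$. Apply Birkhoff's theorem to $F$ and to $E_a=\sup_{s\ge a}|F_s-F|$. With (\ref{integral}), this shows that almost surely
\[
\limsup_{t\to\infty}\bigl|V(X_q,X_{g_tq})/t-v\bigr|\le\int E_a\,d\nu .
\]
The right-hand side tends to $0$ as $a\to\infty$.
\end{proof}

\section{Volumes of mapping tori}\label{sectori}

A closed orbit of $g_t$ in $\Q/\M_g$ comes from a pseudo-Anosov map $\phi$, and has length $\log\lambda(\phi)$. We say that finite sets $\mathcal O_n$ of closed orbits \emph{equidistribute} toward $\nu$ if the averages of the invariant probability measures on their orbits converge weakly to $\nu$.

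\begin{theorem}\label{tori}
Suppose $\mathcal O_n$ equidistributes toward an invariant measure $\nu$ on a stratum with constant $v$. If $\phi$ is chosen uniformly from $\mathcal O_n$, then $\vol(M_\phi)/\log\lambda(\phi)\to v$ in probability.
\end{theorem}

In any component of a stratum, the closed orbits of length at most $R$ equidistribute toward the Masur--Veech measure of that component \cite{Ha,EMR}. Asymptotically all pseudo-Anosov classes are primitive and lie in the principal stratum \cite{EMi,EMR}. So Theorem~\ref{introtori} follows from Theorem~\ref{tori}.

Closed orbits form a set of measure zero, so the proof needs some continuity of the function $F$.

\begin{lemma}\label{cont}
Suppose $\xi^-(q)$ is uniquely ergodic. Then $F_{s_n}(q_n)$ converges, to a limit depending only on $q$, whenever $q_n\to q$ and $s_n\to\infty$.
\end{lemma}

\begin{proof}
Put $X_n=X_{q_n}$ and $Y_n=X_{g_{-s_n}q_n}$. Pass to any subsequence along which $S(X_n,Y_n)$ converges. Then $Q(X_n,Y_n)$ converges algebraically to a manifold $Q$ which has $X_q$ as a component of its conformal boundary. Let $\gamma_n$ be a shortest curve on $Y_n$. By Lemma~\ref{short}, $\gamma_n\to\xi^-(q)$ projectively. By Bers' inequality, $\gamma_n$ has bounded length in $Q(X_n,Y_n)$. Continuity of length \cite{Br1} shows that $\xi^-(q)$ is unrealizable in $Q$, so it is the ending lamination of the other end. By the Ending Lamination Theorem \cite{BCM}, the pair $(X_q,\xi^-(q))$ determines $Q$. It therefore determines the limit of $S(X_n,Y_n)$.
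\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
The volume of the convex core of $Q(\phi^{-n}X,\phi^nX)$ is $2n\vol(M_\phi)+O(1)$ as $n\to\infty$ \cite{KM,BB}. So for $q$ on the axis of $\phi$, we have
\[
\frac{\vol(M_\phi)}{\log\lambda(\phi)}=\lim_{t\to\infty}\frac1t\int_0^tF_s(g_sq)\,ds .
\]
This lies between the means of $\liminf_sF_s$ and $\limsup_sF_s$ over the closed orbit.

Let $G$ be either of these two functions. It is bounded and has integral $v$, and by Lemma~\ref{cont} it is continuous at $\nu$-almost every point. The same is then true of $G_a=\frac1a\int_0^aG\circ g_s\,ds$. The functions $G$ and $G_a$ have the same mean $G(o)$ on each closed orbit $o$. Hence
\[
\limsup_{n\to\infty}\frac1{|\mathcal O_n|}\sum_{o\in\mathcal O_n}|G(o)-v|\le\int|G_a-v|\,d\nu .
\]
By ergodicity, the right-hand side tends to $0$ as $a\to\infty$.
\end{proof}

\subsection{Dehn filling}
For the example below, and for the next section, we recall how filling affects volume. Let $W$ be an orientable hyperbolic 3-manifold of finite volume, and choose a slope on each cusp. The open cusp neighborhoods on whose boundaries these slopes have length $1$ are embedded and disjoint, by Shimizu's lemma. Suppose $N$ is obtained by filling $W$ along slopes that have length at least $\ell>2\pi$ on the boundaries of disjoint embedded cusp neighborhoods. Then $N$ is hyperbolic, and
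\begin{equation}\label{filling}
\bigl(1-(2\pi/\ell)^2\bigr)^{3/2}\vol(W)\le\vol(N)\le\vol(W).
\end{equation}
Hyperbolicity and the lower bound are \cite[Thm.~1.1]{FKP}, together with geometrization. The upper bound is Thurston's.

\subsection{Example: punctured torus bundles}\label{ptorus}
Let $M_\phi$ be the once-punctured torus bundle with hyperbolic monodromy $\phi\in\SL\Z$, and order the conjugacy classes by $\lambda(\phi)$. We claim that $\vol(M_\phi)/\log\lambda(\phi)\to\pi/2$ in probability.

For odd $n$, the Heisenberg group modulo $n$ defines a characteristic cover of the punctured torus of degree $n^3$. Fill in its $n^2$ punctures. Flat tori then lift to a closed $\SL\R$-orbit of surfaces with $n^2$ cone points of angle $2\pi n$, for which $v=\frac\pi2n^3(1-n^{-2})$. Closed geodesics equidistribute on the modular surface, so Theorem~\ref{tori} applies to the lifts of the maps $\phi$. The mapping torus of a lift is a filling of an $n^3$-fold cover of $M_\phi$, along slopes of length $n$. The claim follows from (\ref{filling}) on letting $n\to\infty$.

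\section{Volumes of random Heegaard splittings}\label{secvol}

From now on, $N$ is either $N_\phi$ for a uniformly chosen $\phi\in B_T$, or the manifold of a uniformly chosen diagram of complexity at most $L=e^T$.

\begin{theorem}\label{volume}
As $T\to\infty$, the probability that $N$ is hyperbolic tends to $1$, and $\vol(N)/T\to v_g=\frac{5\pi}3(g-1)$ in probability.
\end{theorem}

We must compare $\vol(N_\phi)$ with $V(X,\phi X)$. Following Feller, Sisto and Viaggi \cite{FSV}, we drill out a pants decomposition near each handlebody. What remains splits along totally geodesic surfaces into three pieces, and the middle one has nearly all the volume. The work is to choose the pants decompositions so that the filling slopes are long.

\subsection{The pieces}
Call a pants decomposition $P$ \emph{far from $H$} if each of its curves has distance at least $3$ from $\D$ in the curve graph. An essential annulus or M\"obius band in $H$ misses some meridian. So in this case each curve of $P$ meets every essential disc, annulus and M\"obius band. By Thurston's hyperbolization theorem, $W(P)=H\setminus P$ then has a hyperbolic metric of finite volume, with rank one cusps along $P$ and boundary a union of totally geodesic thrice-punctured spheres. The same holds for
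\[
W(P,P')=(\Sigma\times[0,1])\setminus(P\times\{0\}\cup P'\times\{1\})
\]
whenever the pants decompositions $P$ and $P'$ have no curve in common.

\begin{lemma}\label{middle}
The difference $|\vol W(P,P')-V(X,Y)|$ is bounded in terms of $g$ and upper bounds for the length of $P$ on $X$ and the length of $P'$ on $Y$.
\end{lemma}

\begin{proof}
Every essential annulus in $\Sigma\times[0,1]$ meets $P\cup P'$. So by Bonahon and Otal \cite{BO}, for each $n\ge2$ there is a quasi-Fuchsian manifold $Q(X_n,Y_n)$ whose convex core is bent exactly along $P$ and $P'$, with interior angle $\pi/n$. The double of this core is a hyperbolic orbifold, obtained by filling the double of $W(P,P')$ with singular circles of order $n$. By Mostow rigidity and Thurston's Dehn surgery theorem, the volume of the core tends to $\vol W(P,P')$, and the lengths of the bending curves tend to $0$.

By Sullivan's comparison of the conformal boundary with the boundary of the convex core, the lengths of $P$ on $X_n$ and of $P'$ on $Y_n$ are bounded independently of $P$ and $P'$ once $n$ is large. The set of surfaces on which a pants decomposition has bounded length has bounded Weil--Petersson diameter \cite{Br2}. Hence $|V(X_n,Y_n)-V(X,Y)|$ is bounded. The lemma follows, since $V$ is within a constant of the volume of the core.
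\end{proof}

\subsection{Slope lengths}
Let $W$ be $W(P)$ or $W(P,P')$. Truncate each cusp along a Euclidean cylinder of circumference $1$. For $\gamma\in P$, we identify this cylinder with an annular neighborhood $A_\gamma$ of $\gamma$ in $\Sigma$. A simple curve $\beta$ in minimal position with $P$ crosses the pants in arcs, each of which straightens to a simple geodesic from cusp to cusp. We call these geodesics \emph{seams}. Consecutive seams are joined by arcs across the cylinders, and we call the Euclidean straightenings of these arcs the \emph{corners} of $\beta$. The following is a version of the area estimate of Agol and Lackenby \cite{Ag,La}.

\begin{lemma}\label{corners}
If $W=W(P)$, let $\beta$ be a meridian that minimizes $i(\beta,P)$. If $W=W(P,P')$, let $\beta$ be a curve of $P'$, drawn on $\Sigma\times\{0\}$. Suppose $n=i(\beta,P)\ge3$. Then the corners of $\beta$ have total length at most $\pi n$.
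\end{lemma}

\begin{proof}
Lift $\beta$ to the universal cover of $W$, which is a convex subset of $\mathbb H^3$. We get a chain of seams joining parabolic points $p_i$, one point for each crossing with a lift of a curve of $P$. In the first case the chain is a closed $n$-gon. In the second it is infinite, and is invariant under the parabolic element representing $\beta$.

The $p_i$ are distinct. In the second case, this is because in the universal cover of $\Sigma$ a lift of $\beta$ crosses each lift of a curve of $P$ at most once. In the first case, suppose a lift of a curve of $P$ to the universal cover of $H$ meets a lift of $\beta$ twice. The lifts of the disc bounded by $\beta$ separate. So some subarc has both ends on one lift of $\beta$, on the same side, and has interior disjoint from all the lifts. Surgery on $\beta$ along the image of this subarc gives a simple curve that meets $P$ fewer times. This curve is null-homotopic in $H$, and is essential in $\Sigma$ by minimal position. By Dehn's lemma it is a meridian, contrary to the choice of $\beta$.

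Now span the chain by ideal triangles. In the first case use any triangulation of the polygon, and in the second cone to the fixed point of the parabolic. This gives a $1$-Lipschitz pleated map to $\mathbb H^3$ from a convex ideal polygon $R\subset\mathbb H^2$, whose sides go to the seams. The area of $R$, or of one period of $R$, is at most $\pi n$.

Let $B_i$ be the open horoball at $p_i$ that covers our cusp neighborhood. Shimizu's lemma, applied in the double of $W$, shows that these horoballs are disjoint from one another and from their mirror images. So $B_i$ meets only those boundary planes that contain $p_i$. In a thrice-punctured sphere, a simple geodesic that enters a cusp neighborhood of circumference $1$ runs out of that cusp. Hence each seam meets only the horoballs at its two ends.

Let $B_i'\subset\mathbb H^2$ be the horodisc at the $i$th vertex of $R$ that meets the two adjacent sides in the preimage of $B_i$. Since the pleated map is $1$-Lipschitz, it sends $B_i'\cap R$ into $B_i$. So the sets $B_i'\cap R$ are disjoint, and each misses all the other sides of $R$. Thus $B_i'\cap R$ is a full horocyclic sector, and its area equals the length of its horocyclic side. That length is at least the distance on $\partial B_i$ between the two seams, which is the length of the corner. Summing over the vertices proves the lemma.
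\end{proof}

Fix a pants decomposition $P_0$, with Dehn--Thurston coordinates $(m_\gamma,t_\gamma)_{\gamma\in P_0}$, and a large number $K$. Consider the laminations with $\max m_\gamma<2\min m_\gamma$. Among these, let $U^-$ be the set where $|t_\gamma|<m_\gamma$ for all $\gamma$, and let $U^+$ be the set where $t_\gamma>Km_\gamma$ for all $\gamma$. These are nonempty open subsets of $\PML$. Call $\psi\in\M_g$ \emph{admissible} if $\psi P_0$ is far from $H$ and $\D\subset\psi U^-$.

\begin{proposition}\label{drill}
Let $\psi$ and $\psi'$ be admissible, and put $P=\psi P_0$ and $P'=\phi\psi'P_0$. Suppose that the curves of $P'$ lie in $\psi U^+$, and that the curves of $P$ lie in $\phi\psi'U^+$. Then $N_\phi$ is a Dehn filling of a hyperbolic manifold of volume
\[
\vol W(\psi P_0)+\vol W(P,P')+\vol W(\psi'P_0),
\]
along slopes of length at least $K-C$, where $C$ depends only on $g$.
\end{proposition}

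\begin{proof}
The curves of $P'$ cross those of $P$, so $W(P,P')$ is defined. Thrice-punctured spheres are rigid, so the three pieces glue isometrically to give a complete hyperbolic metric on $N_\phi\setminus(P\cup P')$. The cusp neighborhoods chosen above fit together to give disjoint embedded ones.

By symmetry it is enough to consider the cusp of a curve $\gamma\in P$. Its boundary torus consists of two copies of $A_\gamma$, one in $W(P)$ and one in $W(P,P')$. The filling slope is the double of any arc that crosses $A_\gamma$.

Use $\psi$ to carry the Dehn--Thurston coordinates over to $P$. Let $\beta^-\in\psi U^-$ and $\beta^+\in\psi U^+$ be the curves of Lemma~\ref{corners} in these two pieces. Each has $i(\beta^\pm,P)\le(6g-6)\,i(\beta^\pm,\gamma)$. So each has a corner $a^\pm$ at $\gamma$ of length at most $(6g-6)\pi$, measured in its own copy of $A_\gamma$. As arcs in $A_\gamma$, the corners of a curve wind $t_\gamma/m_\gamma+O(1)$ times, so the windings of $a^+$ and $a^-$ differ by at least $K-O(1)$. The filling slope is therefore homotopic to a loop made of $a^-$, $a^+$, two arcs of length at most $1$, and at least $K-O(1)$ turns in one direction around $\gamma$. Since $\gamma$ has length $1$, the slope has length at least $K-C$.
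\end{proof}

\subsection{Finding the pants decompositions}
The hypotheses of Proposition~\ref{drill} are open conditions, and we can get them from ergodicity.

\begin{lemma}\label{admissible}
For almost every $q$, there is an admissible $\psi$ with $\xi^+(q)\in\psi U^+$.
\end{lemma}

\begin{proof}
The closure $\overline\D$ of $\D$ in $\PML$ has measure zero \cite{Ke,Ga}. So we may assume that $\xi=\xi^+(q)$ is uniquely ergodic and not in $\overline\D$, and that the forward orbit of $q$ is dense in $\Q/\M_g$. Choose $q_0$ whose foliations $\xi^\pm(q_0)$ are uniquely ergodic and lie in $U^\pm$. There are $t_n\to\infty$ and $\psi_n\in\M_g$ such that $q_n=\psi_n^{-1}g_{t_n}q$ converges to $q_0$. Then $\xi\in\psi_nU^+$ for large $n$. It remains to see that $\psi_n$ is eventually admissible.

By Lemma~\ref{short}, the curves of $\psi_nP_0$ converge to $\xi$. By unique ergodicity, so does any sequence of curves at distance at most $2$ from them. Since $\xi\notin\overline\D$, the decomposition $\psi_nP_0$ is eventually far from $H$.

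Next, $i(\cdot,\xi)$ does not vanish on the compact set $\overline\D$. So there is a constant $C$ with $i(\beta,\xi^-(q))\le C\,i(\beta,\xi^+(q))$ for every meridian $\beta$. Hence
\[
i(\psi_n^{-1}\beta,\xi^-(q_n))\le Ce^{-2t_n}\,i(\psi_n^{-1}\beta,\xi^+(q_n)).
\]
Any limit of points of $\psi_n^{-1}\D$ thus has zero intersection with $\xi^-(q_0)$, and so equals it. Therefore $\psi_n^{-1}\D\subset U^-$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
By Proposition~\ref{diagrams}, it suffices to treat $\phi\in B_T$. Fix $\epsilon>0$. By Theorem~\ref{mean} and the Lipschitz property of $V$, almost every ray passes within distance $1$ of only finitely many points $\phi X$ with $|V(X,\phi X)-v_g\,d(X,\phi X)|>\epsilon\, d(X,\phi X)$. By Lemma~\ref{rays}, these $\phi$ have density zero. So
\begin{equation}\label{Vtypical}
V(X,\phi X)/T\to v_g\quad\text{in probability.}
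\end{equation}

Choose $K$ so large that the factor in (\ref{filling}), with $\ell=K-C$, exceeds $1-\epsilon$. Fix $\delta>0$. By Lemma~\ref{admissible}, there are admissible $\psi_1,\dots,\psi_n$ such that $\xi^+(q)\in\bigcup_i\psi_iU^+$ outside a set of $s_X$-measure at most $\delta$. Call $\phi$ \emph{good} if there is an $i$ such that $\psi_iU^+$ contains all the curves of $\phi\psi_1P_0,\dots,\phi\psi_nP_0$. Suppose $\xi^+(q)$ is uniquely ergodic and lies in some $\psi_iU^+$. By Lemma~\ref{short}, all but finitely many of the $\phi$ for which $\phi X$ is within distance $1$ of the ray of $q$ are good. By Lemma~\ref{rays}, both $\phi$ and $\phi^{-1}$ are therefore good outside a set of upper density $O(\delta)$.

For such a $\phi$, let $i$ and $j$ be the indices given by the goodness of $\phi$ and $\phi^{-1}$. Then Proposition~\ref{drill} applies with $\psi=\psi_i$ and $\psi'=\psi_j$. There are only finitely many choices of $(i,j)$. So by Lemma~\ref{middle}, the drilled manifold has volume $V(X,\phi X)+O(1)$, with an error independent of $\phi$. By (\ref{filling}), $N_\phi$ is hyperbolic and
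\[
(1-\epsilon)V(X,\phi X)-O(1)\le\vol(N_\phi)\le V(X,\phi X)+O(1).
\]
Since $\epsilon$ and $\delta$ were arbitrary, the theorem follows from (\ref{Vtypical}).
\end{proof}

\section{Homology of random Heegaard splittings}\label{sechom}

\begin{theorem}\label{homology}
As $T\to\infty$, the probability that $H_1(N;\Z)$ is finite tends to $1$, and
\[
\frac{\log|H_1(N;\Z)|}{\vol(N)}\longrightarrow\frac1{6\pi}+\frac{\pi c_g}{5(g-1)}\quad\text{in probability.}
\]
As $g\to\infty$ the right-hand side is $\frac1{6\pi}+\frac\pi{20g}+o(1/g)$.
\end{theorem}

\subsection{Lyapunov exponents}
Each $Y\in\T$ gives a Hodge norm $\|\cdot\|_Y$ on $H_1(\Sigma;\R)$, and hence on its exterior powers. The logarithm of this norm is Lipschitz in $Y$. For almost every $q$, the norms along the ray $X_{g_tq}$ have Lyapunov exponents $\pm\eta_1,\dots,\pm\eta_g$, where $\eta_1\ge\dots\ge\eta_g$. Trevi\~no proved that $\eta_g>0$ \cite{Tr}. The formula of Eskin, Kontsevich and Zorich \cite[Thm.~2]{EKZ} says that
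\begin{equation}\label{ekz}
\Lambda:=\eta_1+\dots+\eta_g=\frac1{24}\sum_j\frac{d_j(d_j+4)}{d_j+2}+\frac{\pi^2}3c_g=\frac{v_g}{6\pi}+\frac{\pi^2}3c_g .
\end{equation}

Let $a\in\bigwedge^gH_1(\Sigma;\Z)$ be the product of the classes of the curves of $\alpha$, and identify $\bigwedge^{2g}H_1(\Sigma;\Z)$ with $\Z$. Then
\[
|H_1(N_\phi;\Z)|=|a\wedge\phi_*a|
\]
whenever the right-hand side is nonzero. We must show that this particular matrix coefficient grows at the full rate $\Lambda$. The first step uses an observation of Kontsevich and Forni \cite{Fo}.

\begin{lemma}\label{lagrangian}
For almost every $q$, we have $\frac1t\log\|a\|_{X_{g_tq}}\to\Lambda$.
\end{lemma}

\begin{proof}
By Oseledets' theorem, the limit almost surely exists and is at most $\Lambda$. Let $a'$ be the product of a basis of another Lagrangian subspace. The limit for $a'$ equals $\Lambda$ if that subspace is transverse to the $g$-dimensional space of vectors with negative exponent. For given $q$, almost every Lagrangian is. So by Fubini's theorem, for almost every $q$ there is an $a'$ for which the limit is $\Lambda$ for almost every rotation of $q$.

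If $\tau$ is the period matrix of $Y$ in a symplectic basis that begins with the curves of $\alpha$, then $\|a\|_Y^2=1/\det\im\tau$. The transformation law for $\tau$ gives $\|a'\|_Y/\|a\|_Y=|\det(C\tau+D)|$ for constant matrices $C$ and $D$. The logarithm of this ratio is thus harmonic on the Teichm\"uller disc of $q$, and its mean on the circle of radius $t$ is constant. By dominated convergence, the limit for $a$ has mean $\Lambda$ over the rotations of $q$. Being at most $\Lambda$, it equals $\Lambda$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homology}]
Again it suffices to treat $\phi\in B_T$. We use the Hodge norm of $X$. Let $A=\bigwedge^g\phi_*$, and let $\sigma\ge\sigma'$ be its two largest singular values. Since $\phi_*$ is symplectic, $A^{-1}$ has the same singular values. Also $\|b\|_{\phi X}=\|A^{-1}b\|$ for all $b$. So Oseledets' theorem and Lemmas~\ref{lagrangian} and~\ref{rays} show that, in probability,
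\[
\frac{\log\sigma}T\to\Lambda,\qquad
\frac{\log\sigma'}T\to\Lambda-2\eta_g,\qquad
\frac{\log\|A^{-1}a\|}T\to\Lambda .
\]
Since $B_T$ is symmetric under inversion, we also have $\frac1T\log\|Aa\|\to\Lambda$.

Choose unit vectors $u$ and $w$ such that $Ab=\sigma\langle b,w\rangle u+O(\sigma'\|b\|)$ for all $b$. The wedge pairing is $A$-invariant and identifies $\bigwedge^gH_1(\Sigma;\R)$ isometrically with its dual. Therefore
\begin{align*}
\|Aa\|&=\sigma|\langle a,w\rangle|+O(\sigma'),\\
\|A^{-1}a\|=\sup_{\|b\|=1}|a\wedge Ab|&=\sigma|a\wedge u|+O(\sigma').
\end{align*}
Combining these,
\[
|a\wedge Aa|=\sigma|\langle a,w\rangle|\,|a\wedge u|+O(\sigma')=\frac{\|Aa\|\,\|A^{-1}a\|}\sigma+O(\sigma').
\]
Since $\eta_g>0$, the first term dominates. So with probability tending to $1$ the group $H_1(N_\phi;\Z)$ is finite, and $\frac1T\log|H_1(N_\phi;\Z)|\to\Lambda$ in probability.

By Theorem~\ref{volume}, the ratio in the statement tends to $\Lambda/v_g$, which by (\ref{ekz}) has the claimed value. Finally, Aggarwal proved that $c_g\to1/4$ as $g\to\infty$ \cite{Agg}.
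\end{proof}

\subsection{Possible generalizations}
Our proof needs the full action of $\SL\R$. It does not evaluate Viaggi's constant for a random walk, which depends on the generating set and whose typical rays need not equidistribute toward an invariant measure. It would be interesting to know for which natural families of generating sets the ratio in Theorem~\ref{homology} still approaches $1/6\pi$ in large genus.

In Theorem~\ref{homology} we let the complexity go to infinity before the genus. Letting them grow together would need effective forms of Theorem~\ref{mean} and Lemma~\ref{admissible}. The first assertion of Theorem~\ref{mean} is exact for all $g$ and $t$, so for the quasi-Fuchsian part of the problem the open issue is the size of the fluctuations about the mean.

\end{document}
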